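\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newcommand{\e}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Av}{\mathrm{Av}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tk}{\tilde\kappa}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\qed}{\hfill$\square$\medskip}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Convergence of the free energy\\ for arbitrary diluted mean-field models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The bounds of Franz--Leone and Panchenko--Talagrand for diluted spin glasses, recently shown to be exact, require a convexity property of the interaction. We prove that the free energy converges for every integrable interaction, of any arity and on any finite spin space. We deduce that the minimum bisection of a sparse random graph has a scaling limit, and that random regular graphs converge in the local-global sense.
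\end{abstract}

\section{Introduction.}

Fix an integer $p\geq 2$, a number $\alpha>0$ and a finite set $S$. Let $\theta_1,\theta_2,\ldots$ be copies of a random function $\theta:S^p\to\R$, and let $h_1,h_2,\ldots$ be copies of a random function $h:S\to\R$. Take indices $i_{l,j}$ uniform on $[N]=\{1,\ldots,N\}$ and a Poisson r.v.\ $M$ of mean $\alpha N$, all these variables being independent. Finally, let $\Psi$ be a continuous function on the probability measures on $S$. For $\sigma\in S^N$ with empirical measure $\rho_\sigma$, set
\begin{equation}
-H_N(\sigma)=\sum_{j\leq M}\theta_j(\sigma_{i_{1,j}},\ldots,\sigma_{i_{p,j}})+\sum_{i\leq N}h_i(\sigma_i)+N\Psi(\rho_\sigma),
\label{Ham}
\end{equation}
$$
Z_N=\sum_{\sigma\in S^N}\exp(-H_N(\sigma)),\qquad F_N=\frac1N\e\log Z_N .
$$

Building on Franz and Leone \cite{FL}, Panchenko and Talagrand \cite{PT} proved that $F_N\leq \inf_r\Phi_r$, where $\Phi_r$ is the $r$-step replica symmetry breaking bound. They assumed that $S=\{-1,+1\}$, that $\Psi=0$, that $p$ is even, and that
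\begin{equation}
e^{\theta(\sigma)}=a\bigl(1+bf_1(\sigma_1)\cdots f_p(\sigma_p)\bigr),\quad |bf_1\cdots f_p|<1,\quad \e(-b)^n\geq 0\ \ (n\geq1),
\label{PTcond}
\end{equation}
with $f_1,\ldots,f_p$ i.i.d.\ and independent of $b$. Their conjecture that $F_N$ then converges to $\inf_r\Phi_r$ was proved in \cite{OAI}. Panchenko \cite{P1,P2} gave another proof, which covers the even $p$-spin, $K$-sat and antiferromagnetic Potts models. His lower bound holds for general interactions, but the upper bound still depends on a sign in the interpolation. So do the subadditivity proofs of convergence \cite{GT,BGT,G14,Sa}. Some such condition is necessary for the bound of \cite{PT}: if $\theta=\beta\sigma_1\sigma_2$, $h=0$ and $\alpha>1$, then $\Phi_0\leq\log 2+\alpha\log\cosh\beta<\alpha\beta\leq F_N$ for large $\beta$.

We show that convergence needs none of these assumptions.

\begin{theorem}\label{main}
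If $\e\max|\theta|+\e\max|h|<\infty$, then $F_N$ has a finite limit as $N\to\infty$, and $N^{-1}\log Z_N$ converges to this limit in $L^1$.
\end{theorem}

{\bf Example 1.} (Odd $p$-spin model) Theorem \ref{main} applies to $\theta=\beta J\sigma_1\cdots\sigma_p$ for every $p$ and every integrable $J$, symmetric or not. Letting $\beta\to\infty$, we see that the optimum of random MAX-XORSAT, divided by $N$, converges for every arity.

{\bf Example 2.} (Graph homomorphisms) For $p=2$, $\Psi=0$ and nonrandom $\theta$ and $h$, $Z_N$ counts homomorphisms into a weighted graph. We obtain right-convergence of sparse Erd\H os--R\'enyi graphs for all finite targets with positive weights. This was conjectured (see \cite[Section 6.2]{BCG}), and it was proved under a convexity assumption in \cite{G14}.

\medskip
Since $S$ and $\theta$ are arbitrary, many other models can be encoded in the form (\ref{Ham}). Let $G_N$ be either the Erd\H os--R\'enyi graph $G(N,c/N)$ or a uniformly random $d$-regular graph on $[N]$, with $dN$ even. For $\sigma\in S^N$, let $B_r(i,\sigma)$ be the isomorphism class of the ball of radius $r$ in $G_N$, rooted at $i$ and colored by $\sigma$.

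\begin{theorem}\label{local}
Let $f$ be a bounded function from colored rooted balls to a Euclidean space, let $\Psi$ be a continuous function on this space, and let
$$
\mathcal Z_N=\sum_{\sigma\in S^N}\exp N\Psi\Bigl(\frac1N\sum_{i\leq N}f\bigl(B_r(i,\sigma)\bigr)\Bigr).
$$
Then $N^{-1}\log \mathcal Z_N$ converges in probability to a constant.
\end{theorem}

\begin{corollary}\label{cor}
(a) For both choices of $G_N$, the size of the minimum bisection, divided by $N$, converges in probability to a constant.

(b) Random $d$-regular graphs converge almost surely in the local-global sense. That is, for all $r$ and $S$, the set $\mathcal Q_N=\{N^{-1}\sum_i\delta_{B_r(i,\sigma)}:\sigma\in S^N\}$ converges in the Hausdorff distance to a nonrandom set.
\end{corollary}

Part (a) is a standard example of a problem where the interpolation lacks the required convexity; see \cite{DMS} and \cite[Section 4]{G26}. Part (b) answers a question of Hatami, Lov\'asz and Szegedy \cite{HLS}; the notion of convergence goes back to \cite{BR}. We do not obtain a formula for the limit in Theorem \ref{main}, nor a rate of convergence. What should replace $\inf_r\Phi_r$ for a general interaction remains open.

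For fully connected Gaussian models, convergence without convexity was recently proved by Ho \cite{Ho}, and the limit was identified by Chen, Ho and Issa \cite{CHI}. These works use a log-concave conditional law of the disorder. We also work with a conditional law of the disorder, given a spin configuration, but no log-concavity is available here.

We split the sites of a large system at random into many blocks. Keeping one configuration fixed, we replace the clauses, in a bounded number of batches, by clauses that lie inside blocks. Each batch imitates the conditional law of the clauses it replaces. This is possible as long as all blocks look alike, and Sections 3 and 4 show that the symmetry between the blocks is never broken.

\section{The block bound.}

A change of $\theta,h,\Psi$ into $\theta',h',\Psi'$ moves $N^{-1}\log Z_N$ in $L^1$ by at most $\alpha\e\max|\theta-\theta'|+\e\max|h-h'|+\max|\Psi-\Psi'|$. In proving Theorem \ref{main} we can therefore assume that $\theta$ and $h$ take finitely many values and that $\Psi$ is Lipschitz. Then ${\rm Var}(\log Z_N)=O(N)$ by the Efron--Stein inequality, and only the convergence of $F_N$ has to be shown. Let $\Theta$ be the set of values of $\theta$, and let $\theta_*\geq1$ be a bound for $|\theta|$.

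Until Section 7, all objects depend on an integer $n$ that tends to infinity along some sequence. ``Bounded'' means bounded by a nonrandom constant independent of $n$, and $L$ denotes such constants. We write $\Av$ for an average over indices in $[n]$, $\Ent$ for Shannon entropy, $I$ for mutual information, $\KL$ for relative entropy, and $\|\mu\|$ for the total variation norm $\sum_y|\mu(y)|$. Entropies will only be taken of r.v.\ with finitely many values.

Consider $k=k(n)$ such that
\begin{equation}
k\to\infty,\qquad n/k\to\infty,
\label{k}
\end{equation}
and let $\xi=(\xi_i)_{i\leq n}$ be i.i.d.\ uniform on $[k]$. The level sets of $\xi$ are the {\it blocks}. A {\it clause} is a point $e=(\vartheta,i_1,\ldots,i_p)$ of $\mathcal E=\Theta\times[n]^p$, and we set $e(\sigma)=\vartheta(\sigma_{i_1},\ldots,\sigma_{i_p})$. We use two laws on $\mathcal E$. Under both, $\vartheta$ is distributed as $\theta$ and is independent of the indices. Under $u_0$ the indices are independent and uniform. Under $u_1=u_1^\xi$, the index $i_1$ is uniform, and the others are independent and uniform in the block of $i_1$. Each single index is then still uniform on $[n]$.

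Every random clause below is designated as {\it global} or {\it internal}, and its reference law is $u_0$ or $u_1$ accordingly. For a list $Y$ of random clauses and a r.v.\ $X$ that includes $\xi$, let $D(Y|X)\geq0$ be the expected relative entropy of $\p(Y\in\cdot\,|X)$ with respect to the product of the reference laws. The chain rule gives
\begin{equation}
\begin{aligned}
D(Y,Y'|X)&=D(Y|X)+D(Y'|X,Y),\\
D(Y|X,Z)&=D(Y|X)+I(Y;Z|X).
\end{aligned}
\label{chain}
\end{equation}

\begin{theorem}\label{block} (Block bound).
Assume (\ref{k}) and let $m=O(n)$. Let $\omega=(\mathbf h,\sigma,\mathbf e)$ be independent of $\xi$, where $\mathbf h=(h_i)_{i\leq n}$, $\sigma\in S^n$, and $\mathbf e=(e_1,\ldots,e_m)$ is a list of global clauses that is exchangeable given $(\mathbf h,\sigma)$. For every $\delta>0$ and all large $n$, there is a list $\mathbf g=(g_1,\ldots,g_m)$ of internal clauses, defined jointly with $(\omega,\xi)$, such that
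\begin{align}
D(\mathbf g|\mathbf h,\xi)&\leq D(\mathbf e|\mathbf h,\xi)+\delta n,\label{b1}\\
\e\sum_{j\leq m}g_j(\sigma)-D(\mathbf g|\sigma,\mathbf h,\xi)&\geq \e\sum_{j\leq m}e_j(\sigma)-D(\mathbf e|\sigma,\mathbf h,\xi)-\delta n.\label{b2}
\end{align}
\end{theorem}

This takes the place of the interpolation inequality. Its proof is completed in Section 6.

\medskip
{\bf Proof of Theorem \ref{main}.} Choose a sequence of pairs $(N,n)$ with $N\to\infty$ and $n\geq N^2$, along which $F_N$ tends to the lower limit of the free energies and $F_n$ tends to their upper limit. Put $k=\lfloor n/N\rfloor$ and $m=\lfloor\alpha n\rfloor$. Let $(\mathbf h,\mathbf e)$ be the disorder of the model with $n$ sites and exactly $m$ clauses, and let $\sigma$ be sampled from its Gibbs measure. Then $D(\mathbf e|\mathbf h,\xi)=0$, so (\ref{chain}) gives
\begin{align*}
\Ent(\sigma|\mathbf h,\mathbf e)&=\Ent(\sigma|\mathbf h)-D(\mathbf e|\sigma,\mathbf h,\xi),\\
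\Ent(\sigma|\mathbf h,\xi,\mathbf g)&\geq\Ent(\sigma|\mathbf h)-D(\mathbf g|\sigma,\mathbf h,\xi)
\end{align*}
for $\mathbf g$ as in Theorem \ref{block}. Let $n_a$ be the size of block $a$, let $\rho_{\sigma,a}$ be the empirical measure of $\sigma$ on it, and define
$$
Z^*(\mathbf g)=\sum_{\tau\in S^n}\exp\Bigl(\sum_{j\leq m}g_j(\tau)+\sum_{i\leq n}h_i(\tau_i)+\sum_{a\leq k}n_a\Psi(\rho_{\tau,a})\Bigr).
$$
Since $\xi$ is independent of $\sigma$, a variance computation gives $\e\sum_an_a\|\rho_{\sigma,a}-\rho_\sigma\|\leq|S|\sqrt{nk}=o(n)$. A log-partition function is at least mean energy plus entropy, with equality for the Gibbs measure. Hence (\ref{b2}) implies
$$
\e\log Z^*(\mathbf g)\geq nF_n-\delta n-o(n).
$$
Here we also used that fixing the number of clauses costs $O(\sqrt n)$.

Let $\mathbf g^0$ have law $u_1^{\otimes m}$ given $(\mathbf h,\xi)$. Changing one clause changes $\log Z^*$ by at most $2\theta_*$. The bounded differences bound on exponential moments, the entropy inequality and (\ref{b1}) give
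$$
\e\log Z^*(\mathbf g)\leq \e\log Z^*(\mathbf g^0)+\theta_*\sqrt{2m\delta n}.
$$
If the length of $\mathbf g^0$ is made Poisson with mean $\alpha n$, the blocks become independent copies of (\ref{Ham}) of sizes $n_a$. Thus $\e\log Z^*(\mathbf g^0)=\e\sum_an_aF_{n_a}+O(\sqrt n)$. The models of sizes $j$ and $j+1$ can be coupled to differ in $O(1)$ clauses on average, so $|(j+1)F_{j+1}-jF_j|\leq L$. As $\e|n_a-N|=O(\sqrt N)$, we get $\e\sum_an_aF_{n_a}=nF_N+o(n)$. Altogether,
$$
F_n\leq F_N+\delta+\theta_*\sqrt{2\alpha\delta}+o(1),
$$
and $\delta$ is arbitrary. \qed

\section{Flexible systems.}

A {\it system} is a pair $(\omega,W)$, where $W=(W_0,\ldots,W_s)$, $s$ is bounded and $W_0=\xi$ is independent of $\omega$. We require that its law be unchanged by {\it relabeling}, that is, by replacing $\xi$ with $\pi\circ\xi$ for a permutation $\pi$ of $[k]$.

A {\it near copy} of $W$ is a r.v.\ $W'=(\xi',W_1',\ldots,W_s')$, on an extension of the probability space, such that $(\omega,W')$ has the same law as $(\omega,W)$ and
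\begin{equation}
\e\,\#\{i:\xi_i\neq\xi_i'\}=o(n),\qquad I(\omega;W'_{\leq a}|W_{\leq a})=o(n)\quad\mbox{for all }a\leq s.
\label{near}
\end{equation}
This relation is symmetric, because $I(\omega;W_{\leq a})=I(\omega;W'_{\leq a})$. We call the system {\it flexible} if for every r.v.\ $\Phi$ with $\Ent(\Phi)=o(n)$, on any extension, there is a near copy $W'$ that is independent of $\Phi$ given $\omega$. We always take such a $W'$ independent of all other variables given $(\omega,W,\Phi)$. Flexibility is a variant of the extremality property of Ornstein theory, for which see \cite{Au}.

Consider a probability measure $\mu=\mu(\omega,W)$ on a finite set, or a bounded $n\times n$ matrix $C=C(\omega,W)$, that is unchanged by relabeling. We call it {\it stable} if for every near copy
$$
\e\|\mu-\mu'\|\to0,\qquad\mbox{respectively}\qquad \e\,\Av_{i,j}|C(i,j)-C'(i,j)|\to0,
$$
where a prime means evaluation at $(\omega,W')$. By (\ref{near}), stable objects remain stable when a coordinate is appended to $W$.

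The law $u_1$ is stable. Indeed, the uniform laws on two sets $B,B'$ are at distance at most $2|B\triangle B'|/|B|$, and summing over the blocks gives
$$
\|u_1^\xi-u_1^{\xi'}\|\leq \frac{4p}{n}\,\#\{i:\xi_i\neq\xi_i'\}.
$$

A {\it sample} from $\mu$ is a sequence that is i.i.d.\ with law $\mu$ given $(\omega,W)$. The next lemma uses the sequential coupling of Marton \cite{Ma}, together with a bound on the information that this coupling reveals.

\begin{lemma}\label{ext}
The system $(\omega,\xi)$ is flexible. Suppose that $(\omega,W)$ is flexible, that $\mu$ is stable, and that $\mu\leq L\lambda$ for a probability measure $\lambda$ depending only on $\xi$. If $Y$ is a sample from $\mu$ of size $\ell=O(n)$, then $(\omega,(W,Y))$ is a flexible system.
\end{lemma}

{\bf Proof.} We begin with the second claim. Invariance under relabeling is clear. Given $\Phi$, take a near copy $W'$ independent of $\Phi$ given $\omega$, and set $G=(\omega,W,W',\Phi)$. Let $\mu_j$ be the law of $Y_j$ given $(G,Y_{<j})$. Then
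\begin{equation}
\sum_{j\leq\ell}\e\,\KL(\mu_j\|\mu)=I(Y;W',\Phi|\omega,W)=I(Y;\Phi|\omega,W)=o(n).
\label{mart}
\end{equation}
By Pinsker's inequality and stability, the numbers $\eps_j=\|\mu_j-\mu'\|/2$ satisfy $\e\sum_j\eps_j=o(n)$.

Given $(G,Y)$, choose $Y_1',\ldots,Y_\ell'$ independently as follows. With probability $a_j=\min(1,\mu'(Y_j)/\mu_j(Y_j))$ put $Y_j'=Y_j$. Otherwise, draw $Y_j'$ from $(\mu'-\mu_j)_+/\eps_j$. Given $(G,Y_{<j},Y'_{<j})$, the law of $Y_j$ is still $\mu_j$, so the law of $Y_j'$ is $\mu'$ and the mean of $1-a_j$ is $\eps_j$. Thus $Y'$ is i.i.d.\ with law $\mu'$ given $G$. It follows that $(W',Y')$ has the right law jointly with $\omega$, and is independent of $\Phi$ given $\omega$.

It remains to bound
$$
I(\omega;W',Y'|W,Y)\leq I(\omega;W'|W)+I(Y;W'|\omega,W)+I(\omega;Y'|W,W',Y).
$$
The first two terms are $o(n)$ by (\ref{near}) and (\ref{mart}). The third is at most the expected relative entropy of $\p(Y'\in\cdot\,|G,Y)$ with respect to any law that depends only on $(W,W',Y)$. For $0<\eta<1$, use the product of the laws $(1-\eta)\delta_{Y_j}+\eta\lambda'$. Since $(\mu'-\mu_j)_+\leq L\lambda'$, the log-sum inequality bounds the third term by
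$$
\sum_{j\leq\ell}\e\Bigl(\log\frac1{1-\eta}+(1-a_j)\log\frac{L}{\eta\eps_j}\Bigr)
=\ell\log\frac1{1-\eta}+\e\sum_{j\leq\ell}\eps_j\log\frac{L}{\eta\eps_j}.
$$
The last sum is $o(n)$ and $\eta$ is arbitrary, which proves the second claim.

For the first claim, run the same argument with $W$ empty, $Y=\xi$ and $\mu=\lambda$ uniform on $[k]$. The first condition in (\ref{near}) holds because $\p(Y_j\neq Y_j')\leq\e\eps_j$. \qed

Next we show that a conditional law is stable if a few more observations would hardly change it.

\begin{lemma}\label{pred}
Let $(\omega,W)$ be a system and let $X=(\psi(\omega),W)$ for some function $\psi$. Suppose that $Y_1,Y_2,\ldots$ are either

(i) functions of $\omega$ that are exchangeable given $X$, or

(ii) a sample from a stable law $\mu$.

\noindent Assume that, for some constant $c>0$,
\begin{equation}
I(Y_{r+1};Y_{\leq r}|X)\leq Lr/n\qquad\mbox{for }r\leq cn.
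\label{flat}
\end{equation}
Then $\nu=\p(Y_1\in\cdot\,|X)$ is stable. In case (ii), we also have $\e\|\e(\mu|X,Z)-\nu\|\to0$ whenever $I(\omega;Z|W)=o(n)$.
\end{lemma}

{\bf Proof.} Let $\iota=I(\omega;Z|W)=o(n)$. In case (ii), take the sample independent of $Z$ given $(\omega,W)$. In both cases $I(Y_{\leq r};Z|X)\leq I(\omega;Z|X)\leq\iota$. For $r=\lceil\sqrt{n(\iota+1)}\rceil$ we obtain
\begin{equation}
\frac1r\sum_{j\leq r}I(Y_j;Z|X)\leq\frac1r\sum_{j\leq r}\bigl(I(Y_j;Y_{<j}|X)+I(Y_j;Z|X,Y_{<j})\bigr)\leq\frac{Lr}n+\frac\iota r\to0.
\label{advice}
\end{equation}
With Pinsker's inequality this proves the last assertion.

The law $\nu$ is unchanged by relabeling, by the symmetry of the system. Given a near copy, apply (\ref{advice}) with $Z=W'$, and again with the roles of $W$ and $W'$ exchanged. In case (i) we find that, on average over $j\leq r$, the law $\p(Y_j\in\cdot\,|X,X')$ is within $o(1)$ of both $\nu$ and $\nu'$. In case (ii), $\nu$ and $\nu'$ are within $o(1)$ of $\e(\mu|X,X')$ and $\e(\mu'|X,X')$, and the expected distance between these is at most $\e\|\mu-\mu'\|\to0$. \qed

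We will verify (\ref{flat}) by the following maximal inequality.

\begin{lemma}\label{sun}
Let $b$ be nondecreasing on an interval of nonnegative integers, with total increase at most $1$. There are at most $1/\lambda$ points $t$ such that $b(t+r)-b(t)>\lambda r$ for some $r\geq1$.
\end{lemma}

{\bf Proof.} Going from left to right, cover these points by disjoint intervals $[t,t+r)$ with $b(t+r)-b(t)>\lambda r$. Their total length is at most $1/\lambda$. \qed

\section{Equidistribution over the blocks.}

In this section $(\omega,W)$ is flexible. We write $A\preceq B$ if $B-A$ is positive semidefinite. A bounded random function $v:[n]\to\R$, possibly defined on an extension, is {\it tame} if there are a bounded random matrix $\tilde C$ and a stable matrix $C$ such that
\begin{equation}
v\otimes v\preceq\tilde C,\qquad \e\,\Av_{i,j}|\tilde C(i,j)-C(i,j)|\to0.
\label{tame}
\end{equation}
Bounded random constants are tame, and so are bounded functions determined by $\omega$. Products of tame functions are tame, by the Schur product theorem.

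A {\it monomial} is a function $\one(\vartheta=\vartheta_0)v_1(i_1)\cdots v_p(i_p)$ on $\mathcal E$ with tame factors $v_l$. A random function on $\mathcal E$ is {\it tame} if, for every $\eta>0$, it is uniformly within $\eta$ of a sum of a bounded number of monomials. Such functions are closed under sums and products and therefore, by the Weierstrass theorem, under composition with continuous functions. For $\omega$ as in Theorem \ref{block}, the function $e\mapsto e(\sigma)$ is tame.

\begin{lemma}\label{equi}
If $f$ is a tame function on $\mathcal E$, then $\e|\int f\,du_1-\int f\,du_0|\to0$.
\end{lemma}

{\bf Proof.} Let $v$ satisfy (\ref{tame}). Write $\bar v$ for its average and $\bar v_a$ for its average over block $a$. It suffices to treat monomials, and for these it suffices to show that $\e\,\Av_i|\bar v_{\xi_i}-\bar v|\to0$.

Let $\Phi_a\in\{-1,+1\}$ be the sign of $\bar v_a-\bar v$, taken to be $+1$ for a tie or an empty block. Put $\phi_a=\Phi_a-k^{-1}\sum_b\Phi_b$. Then
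$$
\Av_i|\bar v_{\xi_i}-\bar v|=\Av_i\,\phi_{\xi_i}v(i)-\bar v\,\Av_i\,\phi_{\xi_i}.
$$
The last term tends to zero in $L^1$, since $|\Av_i\phi_{\xi_i}|\leq\sum_a|n_a/n-1/k|$. As $\Ent(\Phi)\leq k\log2=o(n)$, there is a near copy $W'$ independent of $\Phi$ given $\omega$. By (\ref{tame}), (\ref{near}) and the stability of $C$,
$$
\e\bigl(\Av_i\,\phi_{\xi_i}v(i)\bigr)^2\leq\e\,\Av_{i,j}\,\phi_{\xi_i}\phi_{\xi_j}\tilde C(i,j)
=\e\,\Av_{i,j}\,\phi_{\xi'_i}\phi_{\xi'_j}C'(i,j)+o(1).
$$
Given $(\omega,\Phi)$, the law of $W'$ is invariant under relabeling, and relabeling does not change $C'$. We may therefore replace $\phi_{\xi_i'}\phi_{\xi_j'}$ by the average of $\phi_{\pi(\xi_i')}\phi_{\pi(\xi_j')}$ over all permutations $\pi$. Since $\sum_a\phi_a=0$, this average is $O(1/k)$ when $\xi_i'\neq\xi_j'$. The expected proportion of the other pairs is at most $1/k+1/n$. The right side thus tends to zero. \qed

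Internal clauses form a set of vanishing $u_0$-measure, so a density with respect to $u_0$ must be smoothed before it can be restricted to them. We use a form of the regularity lemma \cite{FK}, based on the similarity distance of \cite{LS}, that depends continuously on the density.

\begin{lemma}\label{smooth}
Let $\kappa u_0$ be a stable law on $\mathcal E$, with $1/K\leq\kappa\leq K$ and $K$ bounded, and let $\delta>0$. There is a probability density $\tk$ with respect to $u_0$, which is a function of $\kappa$, satisfies $1/K\leq\tk\leq K$, and has the following properties.

(a) $\tk$ is tame. In each approximating sum of monomials, the factors $v$ can be chosen as functions of $\kappa$ that satisfy $v\otimes v\preceq\Gamma$ for one stable matrix $\Gamma$ with nonnegative entries.

(b) The laws $\mu_0=\tk u_0$ and $\mu_1=\tk u_1/z$, where $z=\int\tk\,du_1$, are stable.

(c) Let $\mathcal G$ consist of the functions $e\mapsto e(\tau)$, $\tau\in S^n$, and of the logarithms of convex combinations of possible values of $\tk$. Then
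$$
\e\sup_{g\in\mathcal G}\Bigl|\int(\kappa-\tk)g\,du_0\Bigr|\leq\delta.
$$
\end{lemma}

{\bf Proof.} Equip $[n]$ with the uniform probability, and let matrices act on $L^2([n])$ as integral kernels. For $l\leq p$, regard $\kappa$ as the kernel of an operator $\kappa_{(l)}$ from $L^2$ of the coordinates other than $i_l$ to $L^2([n])$. Put
$$
C=\sum_{l\leq p}\kappa_{(l)}\kappa_{(l)}^*.
$$
This is a stable positive semidefinite matrix with entries in $[0,R]$, where $R=pK^2$. Let $C_i\in L^2([n])$ be its rows, $\lambda_1\geq\lambda_2\geq\ldots$ its eigenvalues and $\chi_a$ its orthonormal eigenfunctions. The coordinates $v_a(i)=\la C_i,\chi_a\ra=\lambda_a\chi_a(i)$ of the rows satisfy
\begin{equation}
|v_a|\leq R,\qquad v_a\otimes v_a\preceq RC,\qquad\sum_{a>d}v_a(i)^2\leq\lambda_{d+1}C(i,i)\leq R^2/d.
\label{compact}
\end{equation}
Let $\Delta(i,j)=\|C_i-C_j\|_2^2$. For a constant $\beta>0$, define
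$$
P(i,y)=\frac{e^{-\beta\Delta(i,y)}}{w_i},\quad w_i=\Av_y\,e^{-\beta\Delta(i,y)},\quad
Q(i,j)=\Av_y\frac{P(i,y)P(j,y)}{\Av_{x}P(x,y)}.
$$
Then $Q$ is a symmetric Markov operator with spectrum in $[0,1]$. Let $\kappa_\beta$ be the result of applying $Q$ to each of the $p$ indices of $\kappa$. It is a probability density with values in $[1/K,K]$. We check that every $\kappa_\beta$ satisfies (a) and (b), and then choose $\beta$.

The entries of $P$ are bounded above and away from zero. Hence $Q(i,j)$ is bounded, and depends on $i$ as a Lipschitz function of the row $C_i$, with a bounded Lipschitz constant. In the same sense, $\kappa_\beta(\vartheta,i_1,\ldots,i_p)$ is a Lipschitz function of $C_{i_1},\ldots,C_{i_p}$. By the last bound in (\ref{compact}) and the Weierstrass theorem, it is uniformly within any given $\eta$ of a polynomial in $(v_a(i_l))_{a\leq d,l\leq p}$, where $d$, the degree and the coefficients are bounded. This proves (a), with $\Gamma(i,j)=L(1+C(i,j))^q$ for $L$ and $q$ large enough.

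Given a near copy, put $d_i=\|C_i-C_i'\|_2$ and $\bar d=\Av_id_i$, so that $\e\bar d\to0$. From $|\Delta(i,j)-\Delta'(i,j)|\leq4R(d_i+d_j)$ we get $|Q(i,j)-Q'(i,j)|\leq L(d_i+d_j+\bar d)$, and then
$$
|\kappa_\beta-\kappa_\beta'|(\vartheta,i_1,\ldots,i_p)\leq L\Bigl(\sum_{l\leq p}d_{i_l}+\bar d+\int|\kappa-\kappa'|\,du_0\Bigr).
$$
Each index is uniform under both $u_0$ and $u_1$. Since $u_1$ is stable and $z\geq1/K$, (b) follows.

We turn to (c). By (\ref{compact}), for every $\eta>0$ we can partition $[n]$ into a bounded number $L_\eta$ of cells within which $\Delta\leq\eta$. Jensen's inequality gives $\Av_yP(i,y)\log P(i,y)\geq0$, so
$$
\Av_{i,y}P(i,y)\Delta(i,y)\leq-\beta^{-1}\Av_i\log w_i\leq\eta+\beta^{-1}\log L_\eta.
$$
By convexity and the triangle inequality,
$$
\|(1-Q)C\|_{\rm HS}^2\leq\Av_{i,j}Q(i,j)\Delta(i,j)\leq4\,\Av_{i,y}P(i,y)\Delta(i,y).
$$
Moreover, $\|(1-Q)\kappa_{(l)}\|_{\rm op}^2\leq\|(1-Q)C(1-Q)\|_{\rm op}\leq\|(1-Q)C\|_{\rm HS}$. So these operator norms tend to zero as $\beta\to\infty$, uniformly in $n$ and $\kappa$.

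For $g:\mathcal E\to\R$, let $\|g\|_*$ be the infimum of $\sum_t|c_t|$ over the representations $g=\sum_tc_tg_{t,0}(\vartheta)\prod_lg_{t,l}(i_l)$ with all $|g_{t,l}|\leq1$. This norm is submultiplicative. Applying $Q$ to one index at a time, we obtain
\begin{equation}
\Bigl|\int(\kappa-\kappa_\beta)g\,du_0\Bigr|\leq\eps(\beta)\|g\|_*,
\label{cut}
\end{equation}
where $\eps(\beta)\to0$ as $\beta\to\infty$, uniformly in $n$ and $\kappa$.

Fix $0<\eta<1$ and define $\beta_1=1,\beta_2,\ldots$ recursively. The norm $\|\kappa_{\beta_j}\|_*$ is bounded, because $Q$ has bounded entries. Approximating the logarithm on $[1/K,K]$ by a polynomial, we find a constant $L_j\geq\|\kappa_{\beta_j}\|_*$ such that every member of the class $\mathcal G$ associated with $\kappa_{\beta_j}$ is uniformly within $\eta$ of a function of norm $\|\cdot\|_*\leq L_j$. Choose $\beta_{j+1}$ so that $2L_j\eps(\beta_{j+1})\leq\eta^2$.

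The spectrum of $Q$ lies in $[0,1]$, so $\la\kappa,\kappa_\beta\ra\geq\|\kappa_\beta\|_2^2$ in $L^2(u_0)$. Together with (\ref{cut}), this gives
$$
\|\kappa_{\beta_{j+1}}-\kappa_{\beta_j}\|_2^2\leq\|\kappa_{\beta_{j+1}}\|_2^2-\|\kappa_{\beta_j}\|_2^2+\eta^2.
$$
Summing over $j$, we find a nonrandom $j\leq K^2/\eta^2+1$ for which the left side has expectation at most $2\eta^2$. Take $\tk=\kappa_{\beta_j}$. Comparing both $\kappa$ and $\tk$ with $\kappa_{\beta_{j+1}}$, we bound the expectation in (c) by $\eta^2+2\eta+2\eta(\theta_*+\log K)$. This is at most $\delta$ for small $\eta$. \qed

\section{Global and internal clauses.}

We now show that the two laws $\mu_0$ and $\mu_1$ have the same cost in relative entropy, whichever part of $\omega$ is observed.

\begin{proposition}\label{swap}
In the setting of Lemma \ref{smooth}, let $X=(\psi(\omega),W)$. Let $Y^0$ be a sample of global clauses from $\mu_0$ and $Y^1$ a sample of internal clauses from $\mu_1$, both of size $\ell=O(n)$. Then
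$$
D(Y^1|X)=D(Y^0|X)+o(n).
$$
\end{proposition}

{\bf Proof.} Fix $\eta>0$. By Lemma \ref{smooth}(a), there is a sum $f$ of monomials with $|f-\tk|\leq\eta$ whose factors satisfy $v\otimes v\preceq\Gamma$, where $\Gamma$ is stable and has entries in $[0,L_0]$. Let $\tau_i$ be the list of the values $v(i)$ of all these factors, rounded to a fixed fine grid. It takes values in a set $\mathcal T$ of bounded size.

We reveal two kinds of extra data, generated independently of each other and of the clauses given $(\omega,W)$. A {\it probe} consists of a uniform pair $(i,j)$ and a bit that equals $1$ with probability $\Gamma(i,j)/L_0$. Its law is stable and is at most twice the uniform law. A {\it round of pins} consists of $p$ independent uniform sites of $[n]$, $p$ independent uniform sites in each nonempty block, and the values of $\tau$ at all these sites.

Let $0\leq s<\ell$, $0\leq t<\eta n$ and $0\leq q<q_0$, where the constant $q_0$ is chosen below. Let $X_{s,t}$ consist of $X$, of $s$ clauses from $\mu_1$, of $\ell-1-s$ clauses from $\mu_0$, and of $t$ probes. Let $Z_q$ consist of $q$ rounds of pins. Write $\la\cdot\ra$ for the conditional expectation given $(X_{s,t},Z_q)$. Let $\Lambda$ be a bounded Lipschitz function equal to $x\log x$ on $[K^{-2},K^2]$, and set
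$$
\Xi(s,t,q)=\e\int\Lambda(\la\tk/z\ra)\,du_1-\e\int\Lambda(\la\tk\ra)\,du_0 .
$$
By (\ref{chain}), this is the change in $D$ when one more clause is taken from $\mu_1$ instead of $\mu_0$. So $\sum_s\Xi(s,t,q)$ is the difference we wish to estimate, with the probes and pins added to the conditioning. Their locations are independent of the rest given $\xi$, and their values have entropy at most $\eta n+O(k)$. Hence, for all $t$ and $q$,
\begin{equation}
\Bigl|D(Y^1|X)-D(Y^0|X)-\sum_{s<\ell}\Xi(s,t,q)\Bigr|\leq\eta n+O(k).
\label{tele}
\end{equation}

We discard two small sets of triples $(s,t,q)$. First, for fixed $s$, let $-b(t)$ be the entropy of a new probe given $X_{s,t}$. The function $b$ is nondecreasing, with total increase at most $\log2$, and $b(t+r)-b(t)$ is the mutual information in (\ref{flat}) for new probes given $X_{s,t}$. By Lemma \ref{sun}, (\ref{flat}) holds with $L=\eta^{-2}$ outside a proportion $\eta$ of the values of $t$. We discard these values.

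Second, we use the pinning argument of \cite{Mo,CKPZ}. Fix $s,t$ and let $E_q=\Av_i\Ent(\tau_i|X_{s,t},Z_q)$. Draw new indices $\mathbf i=(i_1,\ldots,i_p)$ according to $u_0$ or to $u_1$. Given $i_l$, the preceding indices are distributed like a part of a new round of pins. Therefore
$$
\sum_{l\leq p}I(\tau_{i_l};\tau_{i_1},\ldots,\tau_{i_{l-1}}|\mathbf i,X_{s,t},Z_q)\leq p(E_q-E_{q+1}).
$$
The right side sums over $q$ to at most $p\log|\mathcal T|$. The left side is the expected relative entropy of the conditional law of $(\tau_{i_l})_{l\leq p}$ with respect to the product of its marginals. Let $\hat f$ be obtained from $f$ by replacing each factor $v$ with $\la v\ra$. If the grid is fine enough, Pinsker's inequality gives
\begin{equation}
\e\int|\la f\ra-\hat f|\,du_a\leq\eta,\qquad a=0,1,
\label{factor}
\end{equation}
for all but a bounded number of values of $q$. We choose $q_0$ so that these values form a proportion at most $\eta$, and discard them.

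Now take any sequence of retained triples, one for each $n$. By Lemma \ref{ext}, the system obtained by appending the clauses and probes of $X_{s,t}$ to $W$ is flexible. In this system, $Z_q$ carries $O(k)=o(n)$ additional information about $\omega$. Lemma \ref{pred}(ii), applied to new probes, shows that $\e(\Gamma|X_{s,t})$ is stable and that $\la\Gamma\ra$ is close to it in the sense of (\ref{tame}). Since
$$
\la v\ra\otimes\la v\ra\preceq\la v\otimes v\ra\preceq\la\Gamma\ra,
$$
each $\la v\ra$ is tame, and so is $\Lambda(\hat f)$. Lemma \ref{equi} gives
$$
\e\int\Lambda(\hat f)\,du_1-\e\int\Lambda(\hat f)\,du_0\to0,\qquad\e|z-1|\to0.
$$
With (\ref{factor}) and $|f-\tk|\leq\eta$, we get $|\Xi(s,t,q)|\leq L_K\eta+o(1)$, where $L_K$ depends only on $K$. The error is uniform over the retained triples, because the sequence was arbitrary. For the discarded triples, $|\Xi|\leq L_K$. Averaging (\ref{tele}) over $t$ and $q$, we conclude that
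$$
|D(Y^1|X)-D(Y^0|X)|\leq\eta n+3L_K\eta\ell+o(n),
$$
and $\eta$ is arbitrary. \qed

\section{The replacement scheme.}

Let $\omega$ be as in Theorem \ref{block}. A {\it state} consists of a nonrandom integer $r\leq m$ and a flexible system $(\omega,W)$ with two properties. First, $W=(\xi,\mathbf g)$, where $\mathbf g$ is a list of $m-r$ internal clauses, grouped into batches. Second, $e_1,\ldots,e_r$ are exchangeable given $(\sigma,\mathbf h,W)$. To a state we attach the numbers
\begin{align*}
A&=\e\sum_{j\leq m-r}g_j(\sigma)+\e\sum_{j\leq r}e_j(\sigma)-D(\mathbf g,e_{\leq r}|\sigma,\mathbf h,\xi),\\
B&=D(\mathbf g,e_{\leq r}|\mathbf h,\xi).
\end{align*}
Some choices below depend on $n$ and have a bounded number of possible outcomes. We treat the corresponding subsequences separately, which does not affect flexibility or stability.

\begin{proposition}\label{step}
For $0<\delta<1/10$ there is $c>0$, depending only on $\delta$ and $\theta_*$, with the following property. Given a state with $r\geq\delta n$, there is a state with $r_{\rm new}=r-\ell$ such that, for large $n$,
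$$
\ell\geq cn,\qquad A_{\rm new}\geq A-27\delta\ell,\qquad B_{\rm new}\leq B+27\delta\ell.
$$
\end{proposition}

{\bf Proof.} For $t<r$, let $X_t=(\sigma,\mathbf h,e_{\leq t},W)$. Let $\kappa_t$ be the density with respect to $u_0$ of the law of $e_{t+1}$ given $X_t$, and put $b(t)=D(e_{t+1}|X_t)$. We write $\|\cdot\|_1$ for the norm of $L^1(u_0)$. By exchangeability and Pinsker's inequality, for $t\leq t'<r$,
\begin{equation}
b(t')-b(t)=I(e_{t'+1};e_{t+1},\ldots,e_{t'}|X_t)\geq\tfrac12\bigl(\e\|\kappa_{t'}-\kappa_t\|_1\bigr)^2.
\label{mono}
\end{equation}
Choose an integer $a_0\geq\theta_*$ such that $ae^{-a}\leq\delta$ for $a\geq a_0$, and an integer $a_1$ such that $\delta\sum_{a=a_0}^{a_1}1/a\geq2\theta_*+1$. Set
$$
\gamma=\delta/a_1,\qquad i_0=\lceil4\theta_*/\gamma^2\rceil,\qquad\ell_i=\lfloor\gamma^i\delta n\rfloor\quad(0\leq i\leq i_0).
$$
We will always have $\ell\geq\ell_{i_0}$, which determines $c$.

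Suppose first that $b(r-\ell_{i_0})\geq2\theta_*$. Replace the last $\ell=\ell_{i_0}$ of the clauses $e_1,\ldots,e_r$ by a sample from $u_1$. By Lemma \ref{ext} this gives a state. The energy in $A$ drops by at most $2\theta_*\ell$, while the relative entropy in $A$ drops by at least $2\theta_*\ell$. So $A$ does not decrease, and $B$ does not increase. From now on we assume that $b(r-\ell_{i_0})<2\theta_*$.

\smallskip
{\it Choice of the batch.} There is $i<i_0$ such that $b(r-\ell_{i+1})-b(r-\ell_i)\leq\gamma^2/2$. By Lemma \ref{sun}, applied on $[r-\ell_i,r-\ell_{i+1}]$, there is an integer $t\in[r-\ell_i,r-\ell_i/2]$ such that
$$
b(t+s)-b(t)\leq4s/\ell_i\qquad\mbox{for }s\leq\ell_i/4.
$$
By (\ref{mono}) and Lemma \ref{pred}(i), the law $\kappa_tu_0$ is stable. Put $\ell=r-t$. By (\ref{mono}) again,
\begin{equation}
\sum_{t\leq t'<r}\e\|\kappa_{t'}-\kappa_t\|_1\leq\gamma\ell+2\ell_{i+1}\leq6\gamma\ell.
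\label{const}
\end{equation}

{\it Truncation.} We have
$$
\sum_{a\geq1}\e\int\kappa_t\one(\kappa_t>e^a)\,du_0\leq\e\int\kappa_t\log_+\kappa_t\,du_0\leq b(t)+1\leq2\theta_*+1.
$$
So for some $a\in[a_0,a_1]$ the $a$th term is at most $\delta/a$. Define
$$
\kappa=(1-e^{-a})\min(\kappa_t,e^a)+y,
$$
where the number $y\in[e^{-a},1]$ makes $\kappa$ a probability density. Then $\kappa u_0$ is stable, and $1/K\leq\kappa\leq K$ for $K=e^a+1$. Also $\e\|\kappa-\kappa_t\|_1\leq2\e y\leq4\delta/a$. Since $\log K\leq2a$ and $\gamma\leq\delta/a$, (\ref{const}) yields
\begin{equation}
\log K\sum_{t\leq t'<r}\e\|\kappa_{t'}-\kappa\|_1\leq20\delta\ell.
\label{close}
\end{equation}

{\it The new state.} Apply Lemma \ref{smooth} to $\kappa$, and let $Y^0,Y^1$ be samples of size $\ell$ from $\mu_0,\mu_1$. We remove $e_{t+1},\ldots,e_r$ from the list of retained clauses and append $Y^1$ to $W$; the variable $\omega$ is not changed. The new system is flexible by Lemma \ref{ext}, since $\mu_1\leq K^2u_1$. The law $\mu_1$ is a function of $X_t$ that is symmetric in $e_1,\ldots,e_t$, so these clauses remain exchangeable. We thus have a state.

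\smallskip
{\it Energy.} Each removed clause has mean energy $\e\int e(\sigma)\kappa_t\,du_0$. By Lemma \ref{smooth}(c), this differs from $\e\int e(\sigma)\,d\mu_0$ by at most $4\theta_*\delta/a+\delta\leq5\delta$. By Lemma \ref{equi}, replacing $\mu_0$ with $\mu_1$ changes the latter by $o(1)$. The total energy therefore drops by at most $5\delta\ell+o(n)$.

\smallskip
{\it Entropy.} Let $X$ be either $X_t$ or $(\mathbf h,e_{\leq t},W)$. In view of (\ref{chain}) and Proposition \ref{swap}, it remains to show that in both cases
\begin{equation}
D(Y^0|X)\leq D(e_{t+1},\ldots,e_r|X)+21\delta\ell.
\label{goal}
\end{equation}
Consider
$$
\varphi(y_1,\ldots,y_\ell)=\log\e\Bigl(\prod_{s\leq\ell}\tk(y_s)\Big|X\Bigr).
$$
Then $e^\varphi$ is the conditional density of $Y^0$. Hence $D(Y^0|X)=\e\varphi(Y^0)$ and, because relative entropy is nonnegative,
$$
\e\varphi(e_{t+1},\ldots,e_r)\leq D(e_{t+1},\ldots,e_r|X).
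$$
We pass from one argument of $\varphi$ to the other through the lists
$$
(e_{t+1},\ldots,e_{t+s},Y^0_{s+1},\ldots,Y^0_\ell),\qquad0\leq s\leq\ell.
$$
Since $\tk$ is a function of $X_t$, the sample $Y^0$ is independent of $\omega$ given $X_t$. So, given $(X_{t+s-1},Y^0_{>s})$, the clauses $e_{t+s}$ and $Y_s^0$ have densities $\kappa_{t+s-1}$ and $\tk$. As a function of its $s$th argument, $\varphi$ is a constant plus the logarithm $g$ of a convex combination of possible values of $\tk$. In particular, $g\in\mathcal G$ and $|g|\leq\log K$. By Lemma \ref{smooth}(c), the $s$th replacement changes $\e\varphi$ by at most
$$
\e\Bigl|\int(\kappa_{t+s-1}-\tk)g\,du_0\Bigr|\leq\log K\ \e\|\kappa_{t+s-1}-\kappa\|_1+\delta.
$$
Summing over $s$ and using (\ref{close}) proves (\ref{goal}). \qed

{\bf Proof of Theorem \ref{block}.} By Lemma \ref{ext}, $r=m$ and $W=\xi$ form a state. Apply Proposition \ref{step} as long as $r\geq\delta n$. This takes at most $m/(cn)=O(1)$ steps. Then replace the remaining global clauses by a sample from $u_1$, which lowers $A$ by at most $2\theta_*\delta n$ and does not increase $B$. In total, $A$ has decreased and $B$ has increased by at most $27\delta m+2\theta_*\delta n$. Since $m=O(n)$ and $\delta$ can be taken arbitrarily small, (\ref{b1}) and (\ref{b2}) follow. \qed

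\section{Local Hamiltonians and regular graphs.}

To reduce Theorem \ref{local} to Theorem \ref{main}, we let the spin of a vertex describe its colored neighborhood, and we penalize false descriptions.

\medskip
{\bf Proof of Theorem \ref{local}.} We may assume that $\Psi$ is Lipschitz and that $r\geq1$. We first prove convergence in $L^1$ for the directed multigraph with a Poisson$(\alpha N)$ number of independent uniform edges, carrying i.i.d.\ marks from a finite set. Here $f$ may depend on the directions and the marks.

Fix a large integer $T$, put $d_T=\lceil\log T\rceil$, and give each edge an independent uniform tag in $[T]$. The {\it label} of an end of an edge consists of the mark, the tag, and whether the end is the head or the tail. A vertex is {\it bad} if its degree exceeds $d_T$ or if two ends at it have the same label. Let $U$ be the sum of $1+\deg i$ over the bad vertices. The degrees have bounded exponential moments, so $\e U\leq LN/T$, with $L$ independent of $N$ and $T$. Let $U'$ be the number of vertices whose $r$-ball is not a tree. Then $\e U'=o(N)$.

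A {\it view} of depth $0$ is a color in $S$. A view of depth $s+1$ consists of a color and a set of at most $d_T$ labels, with a view of depth $s$ attached to each label. Write $|x|$ for the size of this set, and $x^-$ for the view $x$ truncated by one level. A coloring of the graph determines recursively the {\it true view} of depth $r$ at each vertex at distance more than $r$ from the bad vertices: one lists the ends at the vertex, and attaches to each the true view, of one depth less, of the neighbor. If the $r$-ball is a tree, it is recovered from the true view by omitting the labels that lead back towards the root. So there is a function $\hat f$ on views, with the same bound as $f$, that equals $f$ of the ball in this case.

We use the views of depth $r$ as spins. An end at $i$ of an edge to $j$ is {\it confirmed} by $x=(x_i)_{i\leq N}$ if its label is listed in $x_i$ with attached view $x_j^-$. Define
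$$
V_i(x)=|x_i|+\deg i-2\,\#\{\mbox{confirmed ends at }i\},\qquad V=\sum_{i\leq N}V_i,
$$
$$
Z_N^T=\sum_x\exp\Bigl(N\Psi\Bigl(\frac1N\sum_{i\leq N}\hat f(x_i)\Bigr)-\sqrt T\,V(x)\Bigr).
$$
This model has the form (\ref{Ham}) with $p=2$, so $N^{-1}\log Z_N^T$ converges in $L^1$ to a constant.

At a vertex that is not bad, $V_i\geq0$, with equality exactly when $x_i$ lists the ends at $i$ and confirms them all. At a bad vertex, $V_i\geq-\deg i$. Let $\mathcal A$ be the set of vertices that are bad or have $V_i\neq0$. Then $V\geq|\mathcal A|-U$. By induction on the depth, at every vertex at distance more than $r$ from $\mathcal A$, $x_i$ is the true view for the coloring given by the colors of the $x_j$. There are at most $(d_T+1)^r(|\mathcal A|+U)$ other vertices, and the logarithm of the number of views is at most a power of $\log T$. Summing over the coloring and over $\mathcal A$, we get
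\begin{align*}
Z_N^T&\leq\mathcal Z_N\,e^{LU'}\sum_{\mathcal A\subseteq[N]}e^{K_T(|\mathcal A|+U)-\sqrt T(|\mathcal A|-U)}\\
&=\mathcal Z_N\,e^{LU'+(K_T+\sqrt T)U}\bigl(1+e^{K_T-\sqrt T}\bigr)^N,
\end{align*}
where $K_T$ is at most a power of $\log T$. Conversely, for each coloring take the views in the graph from which all edges at bad vertices have been deleted. For these $V\leq2U$, and so
$$
Z_N^T\geq\mathcal Z_N\,e^{-LU'-2(K_T+\sqrt T)U}.
$$
Thus $\limsup_NN^{-1}\e|\log Z_N^T-\log\mathcal Z_N|\to0$ as $T\to\infty$, which proves the claim for the marked multigraph. For $\alpha=c/2$, this multigraph can be coupled with $G(N,c/N)$ so that on average $o(N)$ balls differ. This settles the Erd\H os--R\'enyi case.

For regular graphs, give each vertex $d$ ports. Take $\alpha=R$ for a large integer $R$, and let the marks be uniform on $[d]^2\times[R]$. We read an edge from $i$ to $j$ with mark $(a,a',s)$ as a proposal, made in round $s$, to match the ports $(i,a)$ and $(j,a')$. It is accepted if these ports are distinct, are still free, and are touched by no other proposal of that round. The $r$-ball in the graph of accepted proposals is determined by the marked ball of radius $r+R+1$. So the conclusion of the theorem holds for this graph, where we set $f=0$ on balls with loops or multiple edges.

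If a proportion $y$ of the ports is free before a round, the expected number of proposals accepted in it is at least $e^{-4}y^2N-O(1)$. At most $dN/2$ proposals are ever accepted, so the final proportion $y_R$ satisfies $\e y_R^2\leq L/R+o(1)$, with $L$ depending only on $d$. Complete the partial matching uniformly at random. The law of the resulting perfect matching is invariant under permutations of the ports, and is therefore uniform. The completion changes $O(y_RN)$ balls. Letting $R\to\infty$ proves the theorem for the configuration model. That model is simple with probability bounded away from zero \cite{Wo}, and conditioning on this event finishes the proof. \qed

{\bf Proof of Corollary \ref{cor}.} For a function $\varphi$ on $S^N$, the quantity $(\beta N)^{-1}\log\sum_\sigma e^{\beta\varphi(\sigma)}$ is within $\beta^{-1}\log|S|$ of $N^{-1}\max\varphi$. Theorems \ref{main} and \ref{local} therefore also hold for maxima.

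(a) It follows, from Theorem \ref{main} for $G(N,c/N)$ and from Theorem \ref{local} for regular graphs, that for every $\lambda>0$
$$
\frac1N\min_{\sigma\in\{-1,+1\}^N}\Bigl({\rm cut}(\sigma)+\lambda\Bigl|\sum_{i\leq N}\sigma_i\Bigr|\Bigr)
$$
converges in probability to a constant. Here we use that $G(N,c/N)$ and the multigraph can be coupled to differ in $O(1)$ edges on average. Let $\bar d$ be the average degree. Moving the $j$ vertices of lowest degree from the larger side to the smaller one increases the cut by at most $2j\bar d$ and, until balance is reached, lowers the penalty by $2j\lambda$. For $\lambda\geq\bar d$ the minimum thus equals the minimum bisection, up to an additive term $\lambda$ when $N$ is odd. A large fixed $\lambda$ satisfies $\lambda\geq\bar d$ with probability tending to one.

(b) The sets $\mathcal Q_N$ lie in a fixed finite-dimensional simplex. Let $f$ be the indicator vector of the class of the ball, and let $\Psi$ be a negative multiple of the distance to a point $\nu$. We find that ${\rm dist}(\nu,\mathcal Q_N)$ converges in probability to a constant $\varrho(\nu)$. A switching of two edges changes this distance by $O(1/N)$, so it is exponentially concentrated \cite[Theorem 2.19]{Wo}, and the convergence is almost sure. These functions of $\nu$ are $1$-Lipschitz, so almost surely they converge uniformly. Hence $\mathcal Q_N$ converges to $\{\varrho=0\}$ in the Hausdorff distance. \qed

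\end{document}
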